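\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\bH}{\mathbf H}
\newcommand{\bE}{\mathbf E}
\newcommand{\bb}{\mathbf b}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\step}[1]{\medskip\noindent{\bf #1.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{\bf The Sharp Threshold for Weak-Strong Uniqueness\\ for the Unforced Compressible Euler Equations}
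\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the isentropic Euler equations in the plane, with a general pressure law and no external force. Let $\Theta$ be nondecreasing. We prove that a bound $\|\nabla u\|_{L^q}\le Cq\,\Theta(q)$, $q\geq 2$, implies weak-strong uniqueness if and only if $\int^\infty dq/(q\Theta(q))=\infty$. When the integral converges, a steady vortex with this bound is also the initial datum of a continuum of unsteady solutions. These stay away from vacuum, have first derivatives in $L^q$ for all $2\le q<\infty$, and are limits of smooth solutions. In particular, entropy solutions are not unique among functions which have locally bounded variation and are H\"older continuous with every exponent less than one. The proof rests on a local existence theorem for compressible flows with unbounded vorticity.
\end{abstract}

\section{Introduction}

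An inviscid gas moving in the plane at constant entropy obeys the system
\begin{equation}\label{E}
\left\{\begin{array}{rll}
\rho_t+\dv(\rho u)&=~0&\qquad\hbox{(conservation of mass),}\\[1mm]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p(\rho)&=~0&\qquad\hbox{(conservation of momentum).}
\end{array}\right.
\end{equation}
The unknowns are the density $\rho>0$ and the velocity $u$. The pressure $p$ can be any smooth function on $]0,\infty[$ with $p'>0$.

By the theorem of Dafermos and DiPerna \cite{Daf,DiP}, a Lipschitz solution of (\ref{E}) is the only entropy solution with its initial datum. For incompressible flow, Bressan and Shen \cite{BS} observed numerically that a single singular point of the initial vorticity can destroy uniqueness in a way that no admissibility condition can repair: two approximations of one datum, each having a unique solution, lead to different limits. Bressan, Jiang and Liu \cite{BJL} carried this numerical study over to (\ref{E}). Our purpose is to prove that (\ref{E}) is ill posed in this sense, and to find exactly how far from Lipschitz a solution must be before it can lose uniqueness.

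We call a solution {\it almost Lipschitz} if its first derivatives lie in $L^\infty_tL^q_x$ for every $2\le q<\infty$. Given a nondecreasing function $\Theta:[2,\infty[\,\to\,]0,\infty[$, consider the bound
\begin{equation}\label{grad}
\|\nabla u(t)\|_{L^q}~\le~C\,q\,\Theta(q)\qquad\hbox{for all } q\ge 2,
\end{equation}
and the Osgood condition
\begin{equation}\label{osg}
\int_2^\infty\frac{dq}{q\,\Theta(q)}~=~+\infty .
\end{equation}
The main result, Theorem~\ref{t:2}, is the following alternative.
\begin{itemize}
\item[(I)] If (\ref{osg}) holds, an almost Lipschitz solution satisfying (\ref{grad}) is the only admissible weak solution with its initial datum.
\item[(II)] If (\ref{osg}) fails, there is a steady, radially symmetric solution, smooth outside the origin and satisfying (\ref{grad}), from which a continuum of other almost Lipschitz solutions branch off immediately. All of them are limits of smooth solutions on a common time interval.
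\end{itemize}
Statement (I) is a short combination of the arguments in \cite{Daf,DiP,Y}. The new part is (II). For example, uniqueness can fail for a vortex with
$$|\nabla u(x)|~\le~C\,\ln\frac1{|x|}\,\Big(\ln\ln\frac1{|x|}\Big)^{1+\ve}\qquad\hbox{near the origin}$$
if $\ve>0$, but not if $\ve=0$.

\begin{remark}{\rm
Almost Lipschitz solutions belong to $BV_{loc}$ and to $C^\alpha$ for all $\alpha<1$. By the chain rule they produce no entropy. Thus neither $BV$ regularity nor a criterion based on entropy production can choose among the solutions in (II). Smooth solutions are unique, so no choice can depend continuously on the data. When $p=\rho^\gamma$, $\gamma>1$, the same flows solve the full Euler system of an ideal gas. Adding dummy variables, one gets examples in every dimension larger than two.}
\end{remark}

The steady solution in (II) consists of infinitely many concentric unstable rings, with radii $r_n\to0$ and vorticities of size $A_n\to\infty$. We keep finitely many rings and perturb the smallest one. As it breaks up it excites the next one, and so on. The total delay is comparable with the integral in (\ref{osg}). For a compressible fluid this plan meets two obstacles.
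\begin{itemize}
\item[(i)] The approximate solutions must stay free of shocks for a time independent of the number of rings. Their vorticity is not uniformly bounded, and we have no control on the shape of a ring after it has broken up.
\item[(ii)] The rings which break up first emit sound. The other rings amplify this noise exponentially, and it might cancel the signal that we wish to transmit.
\end{itemize}
To overcome (i) we prove a local existence result, Theorem~\ref{t:1}, whose only assumption on the vorticity is $\|\omega_0\|_{L^q}\le Cq^K$ for some $K$. The underlying fact is that a steady eddy deflects a sound wave without changing its temporal frequency. Small eddies are nearly steady in a frame moving with the large ones. For this reason the energy of sound at frequency $2^j$ can only grow at a rate given by a power of $\ln j$, although the velocity gradient at that frequency can be as large as a power of $j$. The same estimate, used in a weaker norm, takes care of (ii).

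The plan of the paper is as follows. Section~\ref{s:2} contains the definitions and the standard tools. In Section~\ref{s:3}, Lemmas~\ref{l:sys}--\ref{l:noise} deal with sound waves, and Lemmas~\ref{l:spec}--\ref{l:ring} with a single ring. In Section~\ref{s:4} we couple the rings and pass to the limit. That section ends with a list of the parameters and with the two theorems.

Non-unique bounded entropy solutions of (\ref{E}) were obtained by convex integration in \cite{DS}, and later from Lipschitz and from smooth data, after the formation of a shock \cite{CDK,CKMS}. In three dimensions, Giri and Kwon \cite{GK} constructed non-unique entropy solutions in $C^\alpha$, $\alpha<1/7$. See \cite{MQ} for an Onsager-type theorem in which the entropy inequality is not imposed. We know of no published example for (\ref{E}) with $BV$ or $W^{1,q}$ regularity. On the side of existence, the low regularity results of Zhang \cite{Z1,Z2} allow a rougher density than we do, but need more than one derivative of the vorticity in $L^2$.

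For incompressible flow, Vishik \cite{V} proved non-uniqueness with $L^q$ vorticity and a force. The force was recently removed by Coiculescu \cite{C1,C2}, by Choi \cite{Choi}, and by Hou, Qin, Song and Zhang \cite{H1}, where a further related manuscript is discussed. All these works pass an instability from small scales to large ones. Our construction is closest to \cite{C1,C2}. One finds there concentric rings with slowly increasing amplitudes, the relay through a multipole moment, and the use of a non-radial moment to tell the limits apart. A sharp criterion for incompressible arrays of neutral vortices, in terms of the growth of $L^q$ norms, is given in \cite{H2}. Neither (i) nor (ii) arises in those papers.

Some techniques are also borrowed. Estimates with a regularity index decreasing in time go back to \cite{BC1,CL}, and Strichartz estimates on short time intervals to \cite{BC2,T}. We obtain a smooth unstable vortex by regularizing a piecewise constant one, as in \cite{CFMS}. The joint use of a velocity norm and a vorticity norm near an unstable flow follows \cite{Lin}.

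\section{Setting of the problem}\label{s:2}

We write $\|\cdot\|_q$ for the norm in $L^q(\R^2)$ and sum over repeated indices. Set
$$c=\sqrt{p'(\rho)},\qquad h=\int_1^\rho\frac{p'(s)}s\,ds,\qquad \sigma=\dv u,\qquad\omega=\curl u,\qquad D=\partial_t+u\cdot\nabla,$$
$$U~\doteq~(h,u),\qquad\qquad\Sigma~\doteq~(\sigma,\nabla h).$$
For smooth solutions, (\ref{E}) gives
\begin{equation}\label{E2}
Dh=-c^2\sigma,\qquad Du=-\nabla h,\qquad\omega_t+\dv(u\omega)=0 .
\end{equation}
In particular, every {\it circular flow} $u=W(r)x^\perp$, $h=h(r)$, with $r=|x|$ and $h'=rW^2$, is a steady solution.

All solutions are defined on a strip $[0,T]\times\R^2$, have density between two positive constants, and satisfy $U\in L^\infty([0,T];L^2\cap L^\infty)$. Such a weak solution is called
\begin{itemize}
\item {\it smooth}, if $U\in C([0,T];H^k)$ for every $k$;
\item {\it almost Lipschitz}, if $\nabla_{t,x}U\in L^\infty([0,T];L^q)$ for every $2\le q<\infty$;
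\item {\it admissible}, if its energy $\int\big(\frac12\rho|u|^2+\int_1^\rho h\big)\,dx$ at a.e.~time is at most the initial one.
\end{itemize}
Each class is contained in the next, and the usual local entropy inequality implies admissibility. If $U$ is almost Lipschitz and $\widetilde U$ is admissible, the relative energy inequality \cite{Daf,DiP} yields
\begin{equation}\label{rel}
\|\widetilde U(t)-U(t)\|_2^2~\le~C\|\widetilde U(0)-U(0)\|_2^2+C\int_0^t\!\!\int|\nabla u|\,|\widetilde U-U|^2\,dx\,dt'
\end{equation}
for a.e.~$t$, where $C$ depends on the bounds for the densities. Its proof consists in testing the equations for $\widetilde U$ with $h-|u|^2/2$ and $u$. This is legitimate here, because these functions are bounded and lie in $H^1(]0,T[\times\R^2)$. We shall answer the following question.

\begin{itemize}
\item[{\bf (Q)}] {\it For which functions $\Theta$ does the bound (\ref{grad}) on an almost Lipschitz solution exclude every other admissible solution with the same initial datum?}
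\end{itemize}

Our initial data will satisfy, for some constants $M_0,K\ge1$,
\begin{itemize}
\item[{\bf (A1)}] $M_0^{-1}\le\rho_0\le M_0$, \ $\|h_0\|_{H^2}+\|u_0\|_2+\|\sigma_0\|_{H^1}\le M_0$, \ {\it and} $\|\omega_0\|_q\le M_0\,q^K$ {\it for all} $q\ge2$.
\end{itemize}
Setting $\mu(t)\doteq\|\Sigma(t)\|_{C^{1/30}}$, we shall first study smooth solutions under the a priori assumption
\begin{itemize}
\item[{\bf (A2)}] {\it One has $T\le1$ and $\int_0^T\mu\,dt\le1$. Moreover, for $t\in[0,T]$ and $q\ge 2$,}
$$M^{-1}\le\rho\le M,\qquad\|U\|_{W^{1,2}}+\|U\|_{W^{1,6}}\le M,\qquad\|\omega\|_q\le Mq^K.$$
\end{itemize}
In this case $U$ is bounded in $C^{2/3}$ as a function of $(t,x)$. Indeed, $\|U_t\|_6\le C$ by (\ref{E2}), while $W^{1,6}\subset C^{2/3}$ and $\|f\|_\infty\le C\|f\|_6^{2/3}\|\nabla f\|_6^{1/3}$.

We now collect some tools, for which \cite{BCD} is a general reference. A {\it multiplier of order $k$} is a Fourier multiplier whose symbol satisfies $|\partial^\alpha P(\xi)|\le C_\alpha(1+|\xi|)^{k-|\alpha|}$. Those of order zero are bounded on $L^q$, $1<q<\infty$, and on $C^\beta$, $0<\beta<1$. We use
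$$\Lambda=(1-\Delta)^{1/2},\qquad R_j=\partial_j\Lambda^{-1},\qquad\hbox{so that}\quad R_j^*=-R_j,\qquad R_jR_j=-1+\Lambda^{-2}.$$
Let $S_n$ be the usual smooth frequency cutoff, with symbol equal to $1$ for $|\xi|\le2^n$ and to $0$ for $|\xi|\ge2^{n+1}$. Put $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$. The Besov space $B^s=B^s_{2,\infty}$ has norm $\sup_j2^{js}\|\Delta_jf\|_2$. For $0<s<1$ it is a real interpolation space between $L^2$ and $H^1$.

\begin{itemize}
\item[{\bf (T1)}] If $P$ has order one, the commutator theorem of Calder\'on and Coifman--Meyer \cite{CM} states that $\|[P,a]\|_{L^2\to L^2}\le C\|a\|_{W^{1,\infty}}$. If $P$ has order zero, the same bound holds for $[P,a]:H^{-1}\to L^2$ and for $[P,a]:L^2\to H^1$. This follows from $[P,a]\Lambda=[P\Lambda,a]-P[\Lambda,a]$ and duality.

\item[{\bf (T2)}] Let $0<s<1$. Since $H^1\subset L^3$, multiplication by $a$ is bounded on $H^{1}$, $H^{-1}$ and $B^s$, with norm $\le C(\|a\|_\infty+\|\nabla a\|_6)$. Moreover $\|f^2\|_{B^s}\le C\|f\|_\infty\|f\|_{B^s}$, and $\|af\|_{B^s}\le C\|a\|_{C^\beta}\|f\|_{B^s}$ if $s<\beta<1$.

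\item[{\bf (T3)}] If $0<1-s<\beta<1$, then
$$\|[a,S_n]f\|_2+\|(a-S_na)S_nf\|_2~\le~C\,2^{-n(s+\beta-1)}\|a\|_{C^\beta}\|f\|_{B^{s-1}}.$$
Indeed, a block $\Delta_jf$ with $j\le n+3$ contributes at most $C2^{-n\beta}\|a\|_{C^\beta}\|\Delta_jf\|_2$. For $j>n+3$ the only contribution is $S_n\big((a-S_{j-3}a)\Delta_jf\big)$, and $2^{-n\beta}$ is replaced by $2^{-j\beta}$.

\item[{\bf (T4)}] Let $v[f]=\nabla^\perp\Delta^{-1}f$ be the Biot--Savart velocity. Then $u=v[\omega]+g$, where $g=\nabla\Delta^{-1}\sigma$. For $1<q<\infty$ one has $\|\nabla v[\omega]\|_q\le C_q\|\omega\|_q$ and $\|\nabla g\|_q\le C_q\|\sigma\|_q$, with $C_q\le Cq$ if $q\ge2$. In addition, $\|\nabla g\|_\infty\le C(\|\sigma\|_{C^{1/30}}+\|\sigma\|_2)$.
\end{itemize}
Finally, we fix two exponents for later use:
$$q_0~=~2.01,\qquad\qquad q_1~=~50/49\qquad(\hbox{so that }2/q_1=1.96).$$

\section{Preliminary lemmas}\label{s:3}

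\subsection{Equations for the sound waves.}

The pair $\Sigma$ contains a rough part which travels with the vorticity. One more material derivative removes it. For a smooth solution we thus define $Y=(y,z)$ by
$$y~\doteq~\Lambda^{-1}(D\sigma+\sigma^2),\qquad\qquad z~\doteq~\Lambda^{-2}\dv\bb,\qquad\bb~\doteq~D\nabla h .$$
Put $\phi=c^2\sigma$. By (\ref{E2}),
\begin{equation}\label{ab}
\Lambda y=-\Delta h+2\det\nabla u,\qquad\qquad\bb=-\nabla\phi-\partial_ih\,\nabla u^i,
\end{equation}
and therefore
\begin{equation}\label{SY}
\nabla h=Ry+\nabla\Lambda^{-2}(h-2\det\nabla u),\qquad\phi=z+\Lambda^{-2}\big(\phi+\dv(\partial_ih\,\nabla u^i)\big).
\end{equation}
Given a vector field $a$, introduce the operators $\Gamma_af=a^iR_if$ and $\Xi_a=-R_j\Gamma_aR_j$, and the matrices
$$\bH=\begin{pmatrix}0&1\\-c^2&0\end{pmatrix},\qquad\qquad\bE_a=\begin{pmatrix}2\Gamma_a^*+3\Xi_a&0\\0&2\Gamma_a+\Xi_a^*\end{pmatrix}.$$
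The entries of $\bE_a$ are sums of terms $Pa^iP'$, where $P,P'$ are multipliers of order zero. If we move $a^i$ to the left, then $\Gamma_a\Lambda$ and $\Xi_a\Lambda$ become $a\cdot\nabla$, while $\Gamma_a^*\Lambda$ and $\Xi_a^*\Lambda$ become $-a\cdot\nabla$, up to multiples of $a\cdot\nabla\Lambda^{-2}$. Hence (T1) gives
\begin{equation}\label{Ea}
\|\bE_a\Lambda-a\cdot\nabla\|_{H^k\to H^k}~\le~C\|a\|_{W^{1,\infty}},\qquad k=0,1.
\end{equation}

\begin{lemma}\label{l:sys}
For every smooth solution one has
\begin{equation}\label{Y}
Y_t+(\bH+\bE_u)\Lambda Y~=~F,
\end{equation}
where the components of $F$ are fixed linear combinations of terms of the following types:
\begin{itemize}
\item[(a)] $R_i(u^i\Lambda^{-1}y)$, \ $\Lambda^{-2}(c^2\Lambda y)$, \ $\Lambda^{-2}(u\cdot\nabla z)$, \ $\Lambda^{-2}\dv(uz)$;
\item[(b)] $P(\kappa(\rho)\sigma^2)$, \ $P|\nabla h|^2$;
\item[(c)] $\Lambda^{-1}P(Z\,\partial U)$, where $Z$ is one of $P'h$, \ $P'\phi$, \ $P'(\partial U\,\partial U)$, \ $\kappa(\rho)\sigma^2$.
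\end{itemize}
Here $P,P'$ are multipliers of order zero, $\kappa$ is a smooth function, and $\partial U$ is any entry of $\nabla U$.
\end{lemma}

\pf {\bf 1.} For any vector field $a$ there holds
\begin{equation}\label{B}
\mathcal B(a)~\doteq~\partial_ju^i\,\partial_ia^j-\sigma\dv a~=~\dv(u\cdot\nabla a-u\dv a)~=~\dv(a\cdot\nabla u-\sigma a).
\end{equation}
From $D\nabla u=-\nabla^2h-(\nabla u)^2$ one gets $(D+\sigma)\det\nabla u=\mathcal B(\nabla h)$. Moreover $(D+\sigma)\Delta h=\dv\bb-\mathcal B(\nabla h)$. By (\ref{ab}) it follows that
$$\Lambda y_t+\dv(u\Lambda y)+\Lambda^2z~=~3\mathcal B(Ry)+3\mathcal B(\nabla h-Ry).$$
Since $\dv Ry=-\Lambda y+\Lambda^{-1}y$, the second expression in (\ref{B}) yields
$$y_t+\Lambda z-2R_i(u^i\Lambda y)-3R_j(u\cdot\nabla R_jy)~=~-3R_i(u^i\Lambda^{-1}y)+3\Lambda^{-1}\mathcal B(\nabla h-Ry).$$
This is the first equation in (\ref{Y}). By (\ref{SY}), the last term is of type (c).

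\step2 Put $\Pi=\frac12|\nabla h|^2+(c^2+\rho p'')\sigma^2$. Applying $D$ to the formula for $\bb$ in (\ref{ab}), we find
$$D\bb~=~-\nabla\big(D\phi-\tfrac12|\nabla h|^2\big)-2\bb_i\nabla u^i~=~-\nabla(c^2\Lambda y-\Pi)-2\bb_i\nabla u^i.$$
Write $\bb=-\nabla z+a$, so that $\dv a=z$ and $a=\nabla(z-\phi)-\partial_ih\,\nabla u^i$. We insert this in $\Lambda^2z_t=\dv(D\bb-u\cdot\nabla\bb)$, and use (\ref{B}) together with
$$2\partial_iz\,\partial_ju^i+u\cdot\nabla\partial_jz~=~2\partial_j(u\cdot\nabla z)-\partial_i(u^i\partial_jz)+\sigma\partial_jz .$$
The result is
\begin{align*}
\Lambda^2z_t~=~&-\Delta\big(c^2\Lambda y-2u\cdot\nabla z-\Pi\big)-\partial_j\partial_i(u^i\partial_jz)\\
&+\dv\big(\sigma\nabla z-2a^i\nabla u^i-a\cdot\nabla u+\sigma a-uz\big).
\end{align*}
Here $\sigma\nabla z=\frac12\nabla(c^2\sigma^2)+\frac12\sigma^2\nabla c^2+\sigma\nabla(z-\phi)$. By (\ref{SY}), both $\nabla(z-\phi)$ and $a$ are sums of terms $P'\phi$ and $P'(\partial U\,\partial U)$. Applying $\Lambda^{-2}$ and using $-\Delta\Lambda^{-2}=1-\Lambda^{-2}$, we obtain the second equation. \eop

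\subsection{Propagation of sound through a rough flow.}

The next lemma is the key estimate. Its point is that the gradient of the small-scale velocity $w$ enters the growth rate only through $\dv w$ and through the product $\|w\|_\infty\|\nabla w\|_\infty$.

\begin{lemma}\label{l:lin}
Given $M\geq 1$, there are $\ve_0,C>0$ with the following property. Let $c,\bar v,w$ be smooth, with all derivatives bounded, and set $X=\partial_t+\bar v\cdot\nabla$. Assume that $M^{-1}\le c\le M$, $\|w\|_\infty\le\ve_0$, $\|\nabla w\|_6\le M$, and
$$1+\|\bar v\|_{W^{1,\infty}}+\|\nabla c\|_\infty+\|Xc\|_\infty+\|Xw\|_\infty+\|\dv w\|_\infty+\|w\|_\infty\|\nabla w\|_\infty~\le~\Upsilon(t).$$
Then the solution operator of $Y_t+(\bH+\bE_{\bar v+w})\Lambda Y=0$, from time $t'$ to time $t\ge t'$, has norm at most $C\exp\big(C\int_{t'}^t\Upsilon\big)$, both on $L^2$ and on $H^1$.
\end{lemma}

\pf {\bf 1.} The equation is well posed in every $H^k$. Indeed, up to an operator of order zero with smooth symbol, it is $Y_t+(\bar v+w)\cdot\nabla Y+\bH\Lambda Y=0$, which is symmetrized by ${\rm diag}(c^2,1)$. We write it as
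$$XY+\cA Y=\mathcal KY,\qquad\cA\doteq(\bH+\bE_w)\Lambda,\qquad\mathcal K\doteq\bar v\cdot\nabla-\bE_{\bar v}\Lambda .$$
By (\ref{Ea}), $\mathcal K$ has norm $\le C\Upsilon$ on $L^2$ and on $H^1$. Below, $\|\cdot\|$ is the operator norm on $L^2$.

Let $G=Pw^iP'$, with $P,P'$ of order zero. Then $\|G\|\le C\|w\|_\infty$, and
\begin{equation}\label{G}
\|[c^2,G]\Lambda\|+\|[X,G]\|+\|[w\cdot\nabla,G]\|~\le~C\Upsilon .
\end{equation}
For the first term, write $[c^2,G]=[c^2,P]w^iP'+Pw^i[c^2,P']$. By (T1) and (T2), this maps $H^{-1}$ into $L^2$ with norm $\le C\Upsilon$. For the second, apply (T1) to
$$[X,G]~=~[\bar v^k,P]\partial_k\,w^iP'+P(Xw^i)P'+Pw^i[\bar v^k,P']\partial_k .$$
The same formula bounds the third term by $C\|w\|_\infty\|w\|_{W^{1,\infty}}$.

\step2 Call $E_1,E_2$ the diagonal entries of $\bE_w$, and define
$$J~\doteq~2\Gamma_w^*-\Xi_w,\qquad\qquad\cS~\doteq~\begin{pmatrix}c^2&J\\J^*&1\end{pmatrix}.$$
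For $\ve_0$ small, $\langle\cS Y,Y\rangle$ is equivalent to $\|Y\|_2^2$. Since $E_1-J=4\Xi_w$ and $J^*+E_2=4\Gamma_w$,
$$\cS\cA~=~\begin{pmatrix}4c^2\Xi_w+[c^2,J]&c^2+JE_2\\-c^2+J^*E_1&4\Gamma_w\end{pmatrix}\Lambda .$$
We claim that $\|\cS\cA+(\cS\cA)^*\|\le C\Upsilon$. Since $\Gamma_w\Lambda=w\cdot\nabla$, the lower diagonal entry of this operator is $-4\dv w$. For the upper one we use (\ref{G}) and $\Xi_w\Lambda=-R_j(w\cdot\nabla)R_j$, which gives
$$c^2\Xi_w\Lambda+(c^2\Xi_w\Lambda)^*~=~[c^2,\Xi_w]\Lambda+\Xi_w[c^2,\Lambda]+R_j(\dv w)R_jc^2 .$$
The entry above the diagonal is $[c^2,\Lambda]+JE_2\Lambda+(E_1\Lambda)^*J$. By (\ref{Ea}), it differs from $[c^2,\Lambda]+[J,w\cdot\nabla]$ by an operator of norm $\le C\|w\|_\infty\|w\|_{W^{1,\infty}}$. The claim now follows from (T1) and (\ref{G}).

We also have $\|[X,\cS]\|\le C\Upsilon$. Hence, for any smooth $Y$,
\begin{equation}\label{en}
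\frac d{dt}\langle\cS Y,Y\rangle~\le~C\Upsilon\|Y\|_2^2+C\|Y\|_2\,\|XY+\cA Y\|_2 .
\end{equation}
This proves the $L^2$ estimate.

\step3 For $\ve_0$ small, $\|\cA Y\|_2$ is equivalent to $\|Y\|_{H^1}$. Moreover
$$(X+\cA)\cA Y~=~[X,\bH+\bE_w]\Lambda Y+(\bH+\bE_w)[\bar v^k,\Lambda]\partial_kY+\cA\mathcal KY,$$
and the right hand side has $L^2$ norm $\le C\Upsilon\|Y\|_{H^1}$. It remains to apply (\ref{en}) to $\cA Y$. \eop

\begin{lemma}\label{l:rough}
Consider a smooth solution satisfying {\bf (A2)}, with $\|U(t)\|_{C^\beta}\le M_\beta$ for some $\beta<1$. Let $s(t)=s_0-\ve t$, where $1-\beta<s_0-\ve<s_0<1$. Then
\begin{equation}\label{lose}
\|Y(t)\|_{B^{s(t)}}~\le~C\|Y(0)\|_{B^{s_0}}+C\int_0^t\|F(t')\|_{B^{s(t')}}\,dt',
\end{equation}
where $C$ depends only on $M,K,\beta,M_\beta,s_0,\ve$.
\end{lemma}

\pf {\bf 1.} By (T4), and by Bernstein's inequality with $q=n$, for $n\ge2$ one has
$$\|\nabla S_nu\|_\infty\le C(\mu+n^{K+1}),\qquad\qquad\|u-S_nu\|_\infty\le C2^{-2n/3}.$$
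Moreover $DS_nu=-S_n\nabla h+[u^i,S_n]\partial_iu$. H\"older's inequality, applied to the kernel of $S_n$, bounds the commutator by $C2^{-n/3}\|u\|_{C^{2/3}}\|\nabla u\|_6$. Thus $\|DS_nu\|_\infty\le C(1+\mu)$.

For $n$ large, take $k=\lceil2(K+1)\log_2n\rceil\le n$ and set
$$\bar v=S_ku,\qquad\qquad w=S_nu-S_ku .$$
Then $\|w\|_\infty+\|u-\bar v\|_\infty\le Cn^{-K-1}$, and $X=D+(\bar v-u)\cdot\nabla$. Hence there is $\bar n$ such that, for $n\geq\bar n$, Lemma~\ref{l:lin} applies with
\begin{equation}\label{rate}
\Upsilon(t)~=~C\big(\mu(t)+(\ln n)^{K+1}\big).
\end{equation}
By interpolation its conclusion holds on $B^s$ as well, uniformly for $s\in[s_0-\ve,s_0]$.

\step2 By (\ref{Y}) and (T3),
$$\big(\partial_t+(\bH+\bE_{S_nu})\Lambda\big)S_nY=S_nF+F_n,\qquad\|F_n\|_2\le C2^{-n(s_0-\ve+\beta-1)}\|Y\|_{B^{s(t)}}.$$
Given $j\ge0$, choose $n=\bar n+\lceil j/(s_0-\ve+\beta-1)\rceil$. Then $\Delta_jS_n=\Delta_j$ and $\|F_n\|_2\le C2^{-j}\|Y\|_{B^{s(t)}}$. Since $(\ln n)^{K+1}/j\to0$ as $j\to\infty$, by (\ref{rate}) the solution operator has norm $\le C2^{\ve j(t-t')}$. In Duhamel's formula we use this bound on $L^2$ for $F_n$, and on Besov spaces for the other terms. This gives
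$$2^{js(t)}\|\Delta_jY(t)\|_2~\le~C\|Y(0)\|_{B^{s_0}}+C\int_0^t\big(\|F\|_{B^{s(t')}}+\|Y\|_{B^{s(t')}}\big)\,dt'.$$
We conclude by taking the supremum over $j$ and using Gronwall's lemma. \eop

\begin{lemma}\label{l:disp}
Assume {\bf (A2)} and let $s=49/50$. If $\sup_t\|Y\|_{B^s}+\int_0^T\|F\|_{B^s}dt\le M'$, then
$$\|Y\|_{L^6([0,T];\,C^{1/30})}~\le~CM',$$
where $C$ depends only on $M$.
\end{lemma}

\pf {\bf 1.} Set $Y_j=\Delta_jY$. We apply $\Delta_j$ to (\ref{Y}), and use (T3) with $\beta=2/3$ and (\ref{Ea}) with $a=S_ju$. Since $\|S_ju\|_{W^{1,\infty}}+2^j\|u-S_ju\|_\infty\le C2^{j/3}$, we obtain
$$\big\|(\partial_t+u\cdot\nabla+\bH\Lambda)Y_j\big\|_2~\le~\|\Delta_jF\|_2+C2^{j/3-js}M'.$$

\step2 Let $l=2^{-3j/5}$. Fix a real Schwartz function $\chi$, with $\chi\ge1$ on $[0,1]^2$ and with compactly supported Fourier transform. Put $\chi_k(x)=\chi(x/l-k)$ for $k\in\mathbb Z^2$. On a time interval $I$ of length $\le l$, starting at $t_0$, call $u_k,c_k,\bH_k$ the values of $u,c,\bH$ at the point $(t_0,lk)$. The functions
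$$f_k~\doteq~(\partial_t+u_k\cdot\nabla+\bH_k|\nabla|)(\chi_kY_j)$$
satisfy
$$\Big(\sum_k\|f_k\|_2^2\Big)^{1/2}\le~C\|\Delta_jF\|_2+C\big(2^{j/3}+l^{2/3}2^j+l^{-1}\big)2^{-js}M'~\le~C\|\Delta_jF\|_2+Cl^{-1}2^{-js}M'.$$
Here the term $l^{2/3}2^j$ comes from freezing the $C^{2/3}$ coefficients. The term $l^{-1}$ accounts for $\nabla\chi_k$, for the bounded operator $\Lambda-|\nabla|$, and for the commutators $[\Lambda,\chi_k]$. The sum of squares of these commutators is estimated by applying (T1) to $\sum_k\pm\chi_k$ and averaging over the signs.

\step3 In the complex unknown $c_ky+iz$, and after a Galilean change of variables, the frozen operator is $\partial_t-ic_k|\nabla|$. Strichartz's inequality \cite{Str} states that $\|e^{it|\nabla|}f\|_{L^6(\R\times\R^2)}\le C\|f\|_{\dot H^{1/2}}$. The frequencies of $\chi_kY_j$ are bounded by $C2^j$. Using also Duhamel's formula and the inequalities of Bernstein and Minkowski, we get
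$$\|Y_j\|_{L^6(I;L^\infty)}~\le~\Big(\sum_k\|\chi_kY_j\|^2_{L^6(I;L^\infty)}\Big)^{1/2}\le~C2^{5j/6-js}M'.$$
Summing over at most $2/l$ intervals gives $\|Y_j\|_{L^6([0,T];L^\infty)}\le C2^{14j/15-js}M'$. Since $s-\frac{14}{15}>\frac1{30}$, we can sum over $j$. \eop

\subsection{Two nonlinear estimates.}

\begin{lemma}\label{l:life}
There exist constants $T,M,C_q>0$, depending only on $M_0,K$ (and $q$), such that the following holds. If $U_0\in\bigcap_kH^k$ satisfies {\bf (A1)}, then the solution of (\ref{E}) is smooth on $[0,T]$ and satisfies {\bf (A2)}, together with
\begin{equation}\label{Wq}
\|U(t)\|_q+\|\nabla_{t,x}U(t)\|_q~\le~C_q,\qquad\quad2\le q<\infty .
\end{equation}
\end{lemma}

\pf {\bf 1.} Consider an interval $[0,T']$, with $T'\le1$, on which the solution is smooth and
\begin{equation}\label{boot}
\int_0^t\mu\,dt'+\|U(t)-U_0\|_2+\|\Sigma(t)-\Sigma(0)\|_{H^{2/3}}~\le~1 .
\end{equation}
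Along particle paths the density changes at most by a factor $e$. In the same way, every solution of $f_t+\dv(uf)=0$ satisfies
\begin{equation}\label{tr}
\|f(t)\|_q\le e\,\|f(0)\|_q,\qquad1\le q\le\infty .
\end{equation}
This applies to $\omega$. By (T4) and the embedding $H^{2/3}\subset L^6$, {\bf (A2)} holds on $[0,T']$ with $M=M(M_0,K)$.

\step2 The last terms in the two identities (\ref{SY}) are bounded in $W^{1,2}\cap W^{1,3}\subset C^{1/3}$. Hence $\|Y(0)\|_{H^1}\le C$ and, for $0<s<1$,
$$\|\Sigma\|_{B^s}\le C(1+\|Y\|_{B^s}),\qquad\qquad\mu\le C(1+\|Y\|_{C^{1/30}}).$$
By (T2), the terms (a) in Lemma~\ref{l:sys} are bounded in $H^1$ by $C\|Y\|_2$, and the terms (b) are bounded in $B^s$ by $C\mu\|\Sigma\|_{B^s}$. The terms (c) are bounded in $H^1$, because $Z$ is bounded in $L^3$ and $\nabla U$ in $L^6$. Therefore
$$\|F\|_{B^s}~\le~C(1+\mu)(1+\|Y\|_{B^s}).$$
We use Lemma~\ref{l:rough} with $\beta=2/3$ and $s_0=1-\ve$, and then Gronwall's lemma. Since $\ve$ is arbitrarily small,
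\begin{equation}\label{Bs}
\sup_t\big(\|Y\|_{B^s}+\|\Sigma\|_{B^s}\big)+\int_0^{T'}\|F\|_{B^s}\,dt~\le~C_s\qquad\hbox{for every }s<1 .
\end{equation}
By the Sobolev embedding, (T4) and (\ref{E2}), this implies (\ref{Wq}).

\step3 Lemma~\ref{l:disp} yields $\int_0^t\mu\,dt'\le Ct^{5/6}$. By (\ref{E2}), $\|U(t)-U_0\|_2+\|\Sigma(t)-\Sigma(0)\|_{H^{-1}}\le Ct$. Interpolating with (\ref{Bs}), we find $T=T(M_0,K)>0$ such that the left hand side of (\ref{boot}) is $\le1/2$ for $t\le\min\{T,T'\}$.

It remains to check that the solution stays smooth as long as (\ref{boot}) holds. By the classical theory \cite{Maj}, it can be continued while $\int\|\nabla U\|_\infty dt$ is finite, and $\|U(t)\|_{H^3}\le C\|U_0\|_{H^3}\exp\big(C\int_0^t\|\nabla U\|_\infty\big)$. By (T4), (\ref{tr}) and the logarithmic inequality of \cite{BKM},
$$\|\nabla U\|_\infty~\le~C\big(1+\mu+\|\omega_0\|_\infty\ln(e+\|U\|_{H^3})\big).$$
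Gronwall's lemma thus excludes blow up before time $T$. \eop

The next lemma says that the sound emitted by a perturbed circular flow is controlled by a very weak norm of the vorticity perturbation.

\begin{lemma}\label{l:noise}
Let $\ov U$ be a smooth circular flow, and let $U$ be a smooth solution with $h(0)=\ov h$ and $\sigma(0)=0$. If both initial data satisfy {\bf (A1)}, then for $t\in[0,T]$ one has
$$\|\sigma(t)\|_{q_0}~\le~C\Big(\|u(0)-\ov u\|_2+\sup_{t'\le t}\|\omega(t')-\ov\omega\|_{q_1}\Big),$$
where $C$ depends only on $M_0,K$.
\end{lemma}

\pf {\bf 1.} Lemma~\ref{l:life} applies to both solutions. In particular, $\|\nabla\ov h\|_{C^{1/30}}\le1/T$. For a circular flow $\sigma=0$, and $\bb=Wh'x^\perp/r$ is divergence free. Hence $\ov Y=0$, and $\ov F=0$ by (\ref{Y}). Denote differences by a hat, as in $\widehat U=U-\ov U$, and set
$$\cN~\doteq~\|\widehat U\|_2+\|\widehat\omega\|_{q_1}+\|\widehat\Sigma\|_2 .$$
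By (T4), $\nabla\widehat U$ has norm $\le C\cN$ in $L^{q_1}+L^2$.

Let $\frac1{80}\le s\le\frac1{40}$. By Bernstein's inequality, $B^s\subset L^{q_0}$, and $L^q\subset B^{s-1}$ whenever $1\le2/q\le1.975$. In particular, $\|\widehat U\|_{q_0}\le C\cN$.

\step2 The functions $\partial U$ and $Z$ in Lemma~\ref{l:sys} are bounded in every $L^q$, $2\le q<\infty$, for both solutions. Multiplication by such a function maps $L^{q'}+L^2$ into $L^q$ whenever $1<q<q'\le2$. Hence the differences of the products $\partial U\,\partial U$ and $Z\,\partial U$ have norm $\le C\cN$ in $L^q$, for each $1<q<q_1$. The same bound thus holds in $B^{s-1}$. Subtracting the identities (\ref{SY}) for the two solutions, we get
$$\|\widehat\Sigma\|_{B^s}\le C(\|Y\|_{B^s}+\cN),\qquad\qquad\|Y(0)\|_{B^s}\le C\cN(0).$$
By interpolation, $\|\widehat\Sigma\|_2\le\ve\|\widehat\Sigma\|_{B^s}+C_\ve\|\widehat U\|_2$. Therefore
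\begin{equation}\label{hat}
\|\widehat\Sigma\|_{B^s}+\cN~\le~C\big(\|Y\|_{B^s}+\|\widehat U\|_2+\|\widehat\omega\|_{q_1}\big).
\end{equation}
Since $s<1/30$, by (T2) the differences of the terms (b) are bounded in $B^s$ by $C(1+\mu)\|\widehat\Sigma\|_{B^s}$. The terms (a) are estimated as before. Hence
$$\|F\|_{B^s}~=~\|F-\ov F\|_{B^s}~\le~C(1+\mu)\big(\|Y\|_{B^s}+\|\widehat U\|_2+\|\widehat\omega\|_{q_1}\big).$$

\step3 We have $\int|\nabla\ov u||\widehat U|^2dx\le C\|\widehat U\|_2\|\widehat U\|_{q_0}$. Thus (\ref{rel}) implies
$$\|\widehat U(t)\|_2~\le~C\|\widehat U(0)\|_2+C\int_0^t\cN\,dt'.$$
By (\ref{Wq}) we can use (\ref{lose}) with $\beta=0.99$, $s_0=1/40$, $\ve=1/80$. Adding the two inequalities and applying Gronwall's lemma, we bound $\|Y(t)\|_{B^{s(t)}}+\|\widehat U(t)\|_2$ by the right hand side in the statement. The conclusion follows from (\ref{hat}). \eop

\subsection{An unstable ring.}

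Let $\Phi$ be a smooth step from $0$ to $1$, whose derivative is even, nonnegative and supported in $[-1,1]$. For $\ve>0$ small, consider the radial vorticity
\begin{equation}\label{Om}
\Omega(r)~=~\sum_{i=1}^3J_i\,\Phi\Big(\frac{r^2-\varrho_i^2}\ve\Big),\qquad(\varrho_1,\varrho_2,\varrho_3)=(1,2,4),\qquad(J_1,J_2,J_3)=(4,-5,1).
\end{equation}
Since $\sum J_i=\sum J_i\varrho_i^2=0$, the function $\Omega$ has compact support and zero mean. Hence $\Omega$ and its velocity $V=v[\Omega]=W(r)x^\perp$ are both supported in $\{3/4\le r\le5\}$.

Let $\D=\{1/2\le r\le6\}$, and let $\mathcal X$ be the space of even, complex distributions in $H^{-1}(\R^2)$ supported in $\D$. We consider the linearized incompressible Euler operator on $\mathcal X$, and the quadrupole moment:
$$\cL f~\doteq~-V\cdot\nabla f-v[f]\cdot\nabla\Omega,\qquad\qquad\M(f)~\doteq~\int(x_1-ix_2)^2f\,dx .$$

\begin{lemma}\label{l:spec}
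One can fix $\ve$ so that $\cL$ has an eigenvalue $\lambda$, with $\gamma\doteq{\rm Re}\,\lambda\in\,]0.24,\,0.27[$, having the following properties.
\begin{itemize}
\item[(i)] There are a smooth eigenfunction $\varphi=\varphi_0(r)e^{2i\theta}$, supported in $\{3/4\le r\le5\}$, and a function $\zeta=\zeta_0(r)e^{-2i\theta}\in C_c^\infty(\{1/4<r<7\})$, such that $a(f)\doteq\int\zeta f\,dx$ satisfies
$$a(\cL f)=\lambda\,a(f),\qquad\qquad a(\varphi)=\M(\varphi)=1 .$$
\item[(ii)] For real $f\in\mathcal X$, put $f^\flat=f-2{\rm Re}\,(a(f)\varphi)$. Then $\|e^{\tau\cL}f^\flat\|_{H^{-1}}\le Ce^{\tau/6}\|f\|_{H^{-1}}$ for $\tau\ge0$.
\item[(iii)] Put $\cF(w)\doteq\int\Omega\,w\cdot\nabla\zeta\,dx$. There is $\kappa_0\ne0$ such that $\cF(v[f])=\kappa_0\M(f)$ for all smooth $f$ supported in $\{r\le1/4\}$.
\end{itemize}
\end{lemma}

\pf {\bf 1.} The operator $-V\cdot\nabla$ generates a group on $\mathcal X$ with norm $\le C(1+|\tau|)$, and the second term of $\cL$ is compact. Hence the essential growth bound of $e^{\tau\cL}$ is $\le0$. It follows that the spectrum in $\{{\rm Re}\,\lambda\ge1/6\}$ consists of finitely many eigenvalues of finite multiplicity, and that on the complementary spectral subspace the semigroup is bounded by $Ce^{\tau/6}$. See \cite[Sections IV.2 and V.3]{EN}.

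The generalized eigenspaces split into angular modes $f=f_\ell(r)e^{i\ell\theta}$ with $\ell$ even. On the mode $0$ one has $\cL=0$, and the modes $\pm\ell$ are conjugate. For $\ell>0$, the radial component of $v[f]$ is
\begin{equation}\label{vr}
\frac{ie^{i\ell\theta}}{2r}\int_0^\infty k(r,r')^\ell f_\ell(r')\,r'dr',\qquad\qquad k(r,r')\doteq\min\Big\{\frac r{r'},\frac{r'}r\Big\}.
\end{equation}
If ${\rm Re}\,\lambda>0$, then $\lambda+i\ell W$ never vanishes. So every generalized eigenfunction has the form $f_\ell=\Omega'\xi/r$, with $\xi\in L^2(|d\Omega|)$. In terms of $\xi$, the operator $\cL$ acts as $-i\mathcal R_\ell$, where
$$\mathcal R_\ell\,\xi(r)~=~\ell\,W(r)\xi(r)+\frac12\int k(r,r')^\ell\,\xi(r')\,d\Omega(r').$$

\step2 Split $L^2(|d\Omega|)$ according to the three layers $r\approx\varrho_i$. The skew-adjoint part of $\mathcal R_\ell$ consists of the blocks which couple the middle layer with the other two. For all $\ell\ge4$ its norm is at most
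$$\tfrac12\sqrt{|J_1J_2|+|J_2J_3|}\;\big(2^{-4}+O(\ve)\big)~=~\tfrac5{32}+O(\ve)~<~\tfrac16 .$$
Hence these modes give no eigenvalue with ${\rm Re}\,\lambda\ge1/6$.

Let $\ell=2$, and use the variable $(r^2-\varrho_i^2)/\ve$ in the $i$-th layer. As $\ve\to0$, the values of $W$ on the three layers tend to $0,\,3/2,\,0$, and $\mathcal R_2$ converges in operator norm. On functions with zero average in each layer, the limit is a real multiplication operator. On functions which are constant in each layer, it is the matrix
$$\frac12\,I+\frac12\begin{pmatrix}3&-5/4&1/16\\1&0&1/4\\1/4&-5/4&0\end{pmatrix}.$$
The last matrix has characteristic polynomial $x^3-3x^2+\frac{99}{64}x-\frac{25}{32}$, which changes sign on $]2.5,\,2.6[$. The other two roots thus have sum in $]0.4,\,0.5[$ and product in $]0.3,\,0.3125[$. They are complex conjugate, with imaginary parts of modulus in $]0.48,\,0.53[$.

For small $\ve$, the part of the spectrum of $-i\mathcal R_2$ in $\{{\rm Re}\,\lambda\ge1/6\}$ is therefore a single, algebraically simple eigenvalue $\lambda$, with $0.24<\gamma<0.27$. For $\cL$, it is the pair $\lambda,\bar\lambda$, in the modes $\pm2$.

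\step3 Let $\xi$ be the eigenfunction and set $\psi(r)=\frac12\int k(r,r')^2\xi\,d\Omega$. The formula $\xi=\psi/(i\lambda-2W)$ extends $\xi$ to all $r>0$, and
$$\psi''+\frac{\psi'}r-\frac{4\psi}{r^2}~=~-\frac{2\Omega'}{r(i\lambda-2W)}\,\psi .$$
Hence $\psi$ and $\xi$ are smooth, and $\psi$ cannot vanish on an interval. Looking at small and large $r$, we conclude that
$$\int r^{-2}\xi\,d\Omega\ne0,\qquad\qquad\int r^2\xi\,d\Omega\ne0 .$$
By the second relation, a multiple $\varphi$ of $r^{-1}\Omega'\xi e^{2i\theta}$ satisfies $\M(\varphi)=1$. Let $\zeta_0$ be a multiple of $\xi$, cut off outside a neighborhood of $\D$. The symmetry of $k$ yields $a(\cL f)=\lambda a(f)$. Since $\lambda$ is simple in the mode $2$, we have $a(\varphi)\ne0$, and we normalize it to $1$. Then $f\mapsto f^\flat$ is the complementary spectral projection, which proves (i) and (ii). Finally, by (\ref{vr}), $\cF(v[f])=-\int\zeta\,v[f]\cdot\nabla\Omega\,dx$ is a nonzero multiple of $\M(f)\int r^{-2}\xi\,d\Omega$. This gives (iii). \eop

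\subsection{Response of the ring to an external field.}

The ring is now fixed. Let $f$ be a smooth, real, even function supported in $\D$, which solves
\begin{equation}\label{ring}
f_\tau+\dv\big((V+v[f]+w)(\Omega+f)\big)=0,\qquad\quad\tau\in[0,\tau^*].
\end{equation}
Here $w$ is a smooth, odd vector field with $\int_0^{\tau^*}\|\dv w\|_\infty d\tau\le1$. We write
$$\delta(\tau)=\|f(\tau)\|_{q_0},\qquad b(\tau)=\|w(\tau)\|_{W^{1,q_0}(\D)},\qquad a(\tau)=a(f(\tau)),$$
$$|\psi|_\beta~\doteq~\int_0^{\tau^*}e^{\beta(\tau^*-\tau)}|\psi(\tau)|\,d\tau,\qquad\qquad\nu_\beta~\doteq~e^{\beta\tau^*}\delta(0)+|b|_\beta .$$
Since $q_0>2$, one has
\begin{equation}\label{sup}
\|v[f]\|_\infty\le C\delta,\qquad\qquad\|w\|_{L^\infty(\D)}\le Cb .
\end{equation}
Given $0<\eta\le10^{-3}$, put $\lambda'=\lambda/(1+\eta)$ and $\gamma'=\gamma/(1+\eta)$. These will be the eigenvalue and the growth rate of the next larger ring. The factor $1/\eta$ in (\ref{emit}) expresses the near resonance between the two rings.

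\begin{lemma}\label{l:ring}
There exist $\delta_*>0$ and $C$, independent of $\eta$ and $\tau^*$, such that the following holds.
\begin{itemize}
\item[(i)] If $\delta\le\delta_*$ on $[0,\tau^*]$ and $\nu_{\gamma'}\le\delta_*^2$, then
\begin{equation}\label{up}
|\delta|_0\le C,\qquad|\delta|_{\gamma'}\le\frac C\eta,\qquad|\delta|_\gamma\le C(1+\tau^*)(1+\nu_\gamma),
\end{equation}
\begin{equation}\label{kick}
\int_0^{\tau^*}\|v[f]+w\|_{L^\infty(\D)}\,d\tau\le\frac18,\qquad\quad\Big|e^{\lambda\tau^*}a(0)+\int_0^{\tau^*}e^{\lambda(\tau^*-\tau)}\cF(w)\,d\tau\Big|\le1 .
\end{equation}
\item[(ii)] If in addition $\delta(\tau^*)=\delta_*$, then
\begin{equation}\label{emit}
|a(\tau^*)|\ge\frac1C,\qquad\qquad\Big|\int_0^{\tau^*}e^{\lambda'(\tau^*-\tau)}\M(f)\,d\tau\Big|\ge\frac1{C\eta}.
\end{equation}
\item[(iii)] If $f(0)=0$, $\delta\le\eta\delta_*$ and $\beta\ge(1+\eta)\gamma$, then \ $\sup\delta+\beta|\delta|_\beta\le C\eta^{-1}|b|_\beta$.
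\end{itemize}
\end{lemma}

\pf {\bf 1.} In this proof the constants do not depend on $\delta_*\le1$. We write (\ref{ring}) as
$$f_\tau~=~\cL f-\dv\big(\Omega w+(v[f]+w)f\big).$$
By Lemma~\ref{l:spec} and (\ref{sup}),
\begin{equation}\label{ode}
\dot a~=~\lambda a+\cF(w)+O(\delta^2+\delta b)~=~\lambda a+O(b+\delta^2),
\end{equation}
\begin{equation}\label{flat}
\|f^\flat(\tau)\|_{H^{-1}}~\le~Ce^{\tau/6}\delta(0)+C\int_0^\tau e^{(\tau-\tau')/6}(b+\delta^2)\,d\tau'.
\end{equation}
The $L^{q_0}$ estimate for the transport equation (\ref{ring}) gives
$$\dot\delta~\le~\|\dv w\|_\infty\delta+C\|v[f]\|_{L^{q_0}(\D)}+Cb~\le~\big(\|\dv w\|_\infty+\tfrac1{10}\big)\delta+C\|f\|_{H^{-1}}+Cb .$$
Here we interpolated between (\ref{sup}) and $\|v[f]\|_{L^2(\D)}\le C\|f\|_{H^{-1}}$. Together with (\ref{flat}), this yields
$$\delta(\tau)~\le~Ce^{\tau/6}\delta(0)+C\int_0^\tau e^{(\tau-\tau')/6}\big(|a|+b+\delta^2\big)\,d\tau'.$$
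Hence, uniformly for $\beta\ge1/5$,
\begin{equation}\label{del}
\sup_\tau e^{\beta(\tau^*-\tau)}\delta(\tau)+\beta|\delta|_\beta~\le~C\big(|a|_\beta+\nu_\beta+|\delta^2|_\beta\big).
\end{equation}
In case (iii), integrating (\ref{ode}) forward gives $|a|_\beta\le C\eta^{-1}|b+\delta^2|_\beta$. For $\delta_*$ small the terms in $\delta^2$ are absorbed by the left hand side of (\ref{del}), and (iii) follows.

\step2 For $\beta\le\gamma$ we integrate (\ref{ode}) backward from $\tau^*$, and obtain
\begin{equation}\label{back}
|a|_\beta~\le~\min\Big\{\tau^*,\frac1{\gamma-\beta}\Big\}\,\big(|a(\tau^*)|+C|b+\delta^2|_\beta\big).
\end{equation}
Under the assumptions in (i), take $\beta=1/5<\gamma'$ in (\ref{del})--(\ref{back}). Absorbing again the terms in $\delta^2$, we find
\begin{equation}\label{exp}
\delta(\tau)~\le~C\big(|a(\tau^*)|+\delta_*^2\big)e^{-(\tau^*-\tau)/5}~\le~C\delta_*e^{-(\tau^*-\tau)/5}.
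\end{equation}
Since $\gamma<2/5$, this implies $|\delta^2|_\gamma+|\delta b|_\gamma\le C\delta_*^2$. Using (\ref{del})--(\ref{back}) with $\beta=\gamma'$ and with $\beta=\gamma$, we get (\ref{up}). By (\ref{sup}), (\ref{ode}) and (\ref{exp}), both quantities in (\ref{kick}) are $\le C\delta_*$. This proves (i), for $\delta_*$ small.

\step3 If $\delta(\tau^*)=\delta_*$, the first inequality in (\ref{exp}) gives $|a(\tau^*)|\ge\delta_*/C$. Multiplying (\ref{ode}) by $e^{\lambda'(\tau^*-\tau)}$ and integrating, we obtain
$$(\lambda-\lambda')\int_0^{\tau^*}e^{\lambda'(\tau^*-\tau)}a\,d\tau~=~a(\tau^*)+O(\delta_*^2).$$
Moreover $\M(f)=a+\M(f^\flat)$, and $|\M(f^\flat)|_{\gamma'}\le C\delta_*^2$ by (\ref{flat}). Since $|\lambda-\lambda'|\le C\eta$, (\ref{emit}) follows once $\delta_*$ is fixed small enough. \eop

\section{Construction of a second solution}\label{s:4}

\subsection{The steady vortex and its approximations.}

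Assume that (\ref{osg}) fails. We can suppose that $\Theta(q)/q$ is nonincreasing, so that $\Theta$ is also continuous. Indeed, the function $\widetilde\Theta(q)=\inf_{2\le q'\le q}\Theta(q')q/q'$ has this property, is nondecreasing, and is $\le\Theta$. It still violates (\ref{osg}), because $1/\widetilde\Theta(2^j)\le\sum_{i=1}^j2^{i+1-j}/\Theta(2^i)$.

Let $0<\eta\le10^{-3}$. For $n$ large, define $A_n,L_n,r_n,\ve_n,d_n$ by
$$A_n=(1+\eta)^n=L_n\Theta(L_n),\qquad r_n=e^{-L_n},\qquad\ve_n=\frac{r_{n+1}}{r_n},\qquad e^{\gamma A_nd_n}=\ve_n^{-4}.$$
The monotonicity of $\Theta$ and of $\Theta(q)/q$ implies
\begin{equation}\label{sc}
\sqrt{1+\eta}\le\frac{L_{n+1}}{L_n}\le1+\eta,\qquad\quad\frac{A_j}{A_i}\le\frac{L_j}{L_i}\quad\hbox{for }j\le i,\qquad\quad A_n\le\Theta(2)L_n^2 .
\end{equation}
Since $L_n$ grows geometrically and (\ref{osg}) fails, the delays $d_n$ are summable:
\begin{equation}\label{sum}
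\sum_nd_n~=~\sum_n\frac{4(L_{n+1}-L_n)}{\gamma A_n}~\le~\frac{4\eta}\gamma\sum_n\frac1{\Theta(L_n)}~<~\infty .
\end{equation}

Only indices $n\ge n_0$ will be used. From now on, $C$ denotes constants depending only on the ring, and $C_\eta$ constants which may also depend on $\eta,\Theta,p$. We write $o(1)$ for a quantity which tends to zero as $n_0\to\infty$ with $\eta$ fixed, uniformly in all other indices. By (\ref{sc}), $\ve_n\le e^{-\eta L_n/3}$. Hence
\begin{equation}\label{small}
\sum_{n\ge n_0}A_n^k\,(\ve_n^{s}+r_n^{s})~=~o(1)\qquad\hbox{for all fixed }k,s>0 .
\end{equation}

Let $h_*(r)=-\int_r^\infty W^2(s)\,s\,ds$, and define
\begin{equation}\label{steady}
\ov u(x)~=~\sum_{n\ge n_0}A_nr_nV(x/r_n),\qquad\qquad\ov h(x)~=~\sum_{n\ge n_0}A_n^2r_n^2\,h_*(|x|/r_n).
\end{equation}
The terms of $\ov u$ have disjoint supports, and $\ov h$ is uniformly small. So $\ov U=(\ov h,\ov u)$ is a circular flow with density close to $1$. It is smooth outside the origin and vanishes for $|x|\ge5r_{n_0}$. By (\ref{small}), the series converge in every $W^{1,q}$, $q<\infty$. For $q\ge2$,
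\begin{equation}\label{Lq}
\|\nabla\ov u\|_q~\le~C\sum_nA_nr_n^{2/q}~\le~Cq\,\Theta(q)\sum_n\Big(\frac{L_n}q+\frac{L_n^2}{q^2}\Big)e^{-2L_n/q}~\le~C_\eta\,q\,\Theta(q).
\end{equation}

Call $\ov U^N$ the smooth circular flow obtained by stopping the sums (\ref{steady}) at $n=N$. Let $U^N$ be the solution with initial datum
\begin{equation}\label{seed}
h(0)=\ov h^N,\qquad\quad u(0,x)=\ov u^N(x)+\ve_N^4A_Nr_N\,v[6\,{\rm Re}\,\varphi](x/r_N).
\end{equation}
These data lie in every $H^k$, because $\varphi$ has zero mean. By (\ref{small})--(\ref{Lq}) they satisfy {\bf (A1)} with $K=2$ and $M_0=C_\eta$, and so does $\ov U^N$. Lemmas~\ref{l:life} and \ref{l:noise} thus apply, on an interval $[0,T]$ independent of $n_0$ and $N$. By uniqueness of smooth solutions, $h$ stays even and $u$ stays odd. By (\ref{sum}) and (T4) we can assume that
\begin{equation}\label{g}
T_0\doteq\sum_{n\ge n_0}d_n<T,\qquad\qquad\int_0^{T_0}\|\nabla g\|_\infty\,dt\le C .
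\end{equation}

\subsection{Propagation of the instability.}

We fix $N$ and drop it from the notation. Write $\omega=\sum_{k=n_0}^N\omega_k$, where $\partial_t\omega_k+\dv(u\omega_k)=0$ and $\omega_k(0)$ is the part of $\omega(0)$ supported in $r_k\D$. Each $\omega_k$ is even, has zero mean, and satisfies (\ref{tr}). Set $\ov\omega_k=A_k\Omega(\cdot/r_k)$, and define
$$\omega_k(t,x)=A_k(\Omega+f_k)(A_kt,\,x/r_k),\qquad\qquad\delta_k(t)=\|f_k(A_kt)\|_{q_0},$$
$$Q_n(t)=\sum_{k\ge n}\int|x|^2|\omega_k-\ov\omega_k|\,dx,\qquad\qquad\M_n(t)=\sum_{k\ge n}\M(\omega_k).$$
Notice that $|\M_n|\le Q_n$, and $Q_{N+1}=0$.

We say that the flow is {\it $n$-separated} at a given time if $\omega_m$ is supported in $r_m\D$ for all $m\le n$, while $\omega_k$ is supported in $\{|x|\le r_n/4\}$ for all $k>n$. In this case each $f_m$, $m\le n$, solves (\ref{ring}) with the field
$$w_m(\tau,x)~=~\frac1{A_mr_m}\Big(g+\sum_{k\ne m}v[\omega_k-\ov\omega_k]\Big)(\tau/A_m,\,r_mx).$$
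Here we used that $v[\ov\omega_k]=0$ on $r_m\D$. The input $I_m(t)\doteq A_m\|w_m(A_mt)\|_{W^{1,q_0}(\D)}$ satisfies
\begin{equation}\label{in}
I_m~\le~C\Big(\sum_{k<m}A_k\delta_k+r_m^{-4}Q_{m+1}+r_m^{-1}\|\sigma\|_{q_0}\Big).
\end{equation}
Indeed, for $k<m$ the field $v[\omega_k-\ov\omega_k]$ is odd, and its gradient is $\le CA_k\delta_k$ on the disc $|x|\le r_k/4$. For $k>m$ the moments of order zero and one of $\omega_k-\ov\omega_k$ vanish, and we use Taylor's formula for the Biot--Savart kernel. Finally, $g$ is odd, so the last term comes from (T4), Poincar\'e's inequality, and $r_m^{-2/q_0}\le r_m^{-1}$.

\begin{lemma}\label{l:casc}
There is a constant $C_1$, depending only on the ring, such that the following holds if $\eta$ is small enough and then $n_0$ is large enough. For every $N\ge n_0$, setting $t_{N+1}=0$, there exist times $t_N,\ldots,t_{n_0}$ such that
\begin{itemize}
\item[{\bf (P1)}] $0<t_n\le t_{n+1}+d_n$ \ and \ $|a(f_n(A_nt_n))|\ge1/C_1$.
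\item[{\bf (P2)}] For $t\in[0,t_n]$ the flow is $n$-separated, and $\|\sigma(t)\|_{q_0}\le r_n^{1.95}$.
\item[{\bf (P3)}] $\displaystyle\int_0^{t_n}e^{\gamma A_{n-1}(t_n-t)}Q_n\,dt\le\frac{C_1r_n^4}\eta$ \ \ and \ \ $\displaystyle\Big|\int_0^{t_n}e^{\lambda A_{n-1}(t_n-t)}\M_n\,dt\Big|\ge\frac{r_n^4}{C_1\eta}$.
\end{itemize}
\end{lemma}

\pf We argue by downward induction. Fix $n$, and assume the statement for all larger indices. Given a time $t^*$, write
$$\langle\psi\rangle_j~\doteq~\int_0^{t^*}e^{\gamma A_j(t^*-t)}|\psi(t)|\,dt,\qquad\qquad O(t)~\doteq~\sum_{m<n}A_m\delta_m(t).$$
The quantity $\langle\psi\rangle_j$ is nondecreasing in $j$ and in $t^*$. Let $t^*$ be the largest time $\le t_{n+1}+d_n$ such that the flow is $n$-separated on $[0,t^*]$, and on this interval
\begin{equation}\label{BS}
\|\sigma\|_{q_0}\le r_n^{1.95},\qquad\delta_m\le\eta\delta_*\quad(m<n),\qquad\langle O\rangle_n\le\eta,\qquad\delta_n\le\delta_* .
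\end{equation}
At $t=0$ all these conditions hold strictly, hence $t^*>0$. We shall prove that the last one is the first to become an equality.

\step1 We begin with the sound, and claim that
\begin{equation}\label{sound}
\big\langle\|\sigma\|_{q_0}\big\rangle_j~\le~r_n^{1.95}\,r_j^{-0.85}\qquad\hbox{for }n_0\le j\le n .
\end{equation}
Given $0<t\le t^*$, let $k\ge n$ be the smallest index with $t_{k+1}<t$. By (\ref{BS}) if $k=n$, and by (P2) otherwise, $\|\sigma(t)\|_{q_0}\le r_k^{1.95}$. By (P1), $t^*-t\le d_n+\cdots+d_k$. Set $s=L_k/L_n\ge1$. Using (\ref{sc}), we get
$$\gamma A_j(t^*-t)~\le~4L_j\sum_{i=n}^k\Big(\frac{L_{i+1}}{L_i}-1\Big)~\le~4L_j\big((1+\eta)\ln s+\eta\big).$$
On the other hand, $r_k^{1.95}\le r_n^{1.95}e^{-1.95L_j(s-1)}$. The claim follows because $t^*\le1$ and
$$\max_{s\ge1}\big\{4.004\ln s-1.95(s-1)\big\}+0.004~=~4.004\ln\frac{4.004}{1.95}-2.05~<~0.85 .$$

\step2 Next, assuming $n<N$, we consider the rings $k>n$. Up to time $t_{n+1}$ their vorticity lies in the disc $|x|\le6r_{n+1}$. At all times $\|\omega_k\|_1\le CA_kr_k^2$ and $\|\omega_k\|_\infty\le CA_k$, so that $\|v[\omega_k]\|_\infty\le CA_kr_k$. For $|x|\le r_n/4$ and $t\le t^*$ we thus have
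$$|u(t,x)|~\le~CA_nr_{n+1}+C|x|\,\big(A_n\delta_n+O+\|\nabla g\|_\infty\big).$$
Consider any time $t'\le t^*$ such that
\begin{equation}\label{aux}
\int_0^{t'}A_n\delta_n\,dt~\le~C_0+1,
\end{equation}
where $C_0$ is the constant in the first inequality of (\ref{up}). By (\ref{g}), (\ref{BS}) and Gronwall's lemma, for $t_{n+1}\le t\le t'$ these rings remain inside the disc
\begin{equation}\label{disc}
|x|~\le~Cr_{n+1}\big(1+A_n(t-t_{n+1})\big)~=~o(1)\,r_n .
\end{equation}
Hence $Q_{n+1}(t)\le CA_nr_{n+1}^4(1+A_n(t-t_{n+1}))^2$, and
\begin{equation}\label{debris}
\int_{t_{n+1}\le t\le t'}e^{-\gamma A_{n-1}(t-t_{n+1})}Q_{n+1}\,dt~\le~C_2\,r_{n+1}^4 .
\end{equation}
It is essential that $C_2$ does not depend on $\eta$. We combine (\ref{debris}) with (P3) for the index $n+1$, and recall the definition of $d_n$. Computing the brackets with $t'$ in place of $t^*$, we find
\begin{equation}\label{Q}
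\langle Q_{n+1}\rangle_n\le C_\eta r_n^4,\qquad\quad\langle Q_{n+1}\rangle_{n-1}\le C_\eta\,\ve_n^{4\eta/(1+\eta)}r_n^4=o(1)\,r_n^4 .
\end{equation}
For $n=N$ these bounds are trivial.

Now consider the ring $n$, with $\tau^*=A_nt'$. We have $\delta_n(0)=0$ if $n<N$, and $\delta_N(0)\le C\ve_N^4$. By (\ref{in}), (\ref{BS}), (\ref{sound}) and (\ref{Q}), for $\eta$ small,
$$\nu_\gamma\le C_\eta,\qquad\qquad\nu_{\gamma'}\le C\eta+o(1)\le\delta_*^2 .$$
Thus Lemma~\ref{l:ring}(i) applies, and improves (\ref{aux}) to $\int_0^{t'}A_n\delta_n\,dt\le C_0$. By continuity, we can take $t'=t^*$ in all of this step. By the first inequality in (\ref{kick}), the support of $\omega_n$ stays in the interior of $r_n\D$. By (\ref{up}) and (\ref{Q}),
\begin{equation}\label{Qn}
\langle Q_n\rangle_n~\le~C_\eta A_nr_n^4 .
\end{equation}

\step3 We now estimate the rings $m<n$, if there are any. Lemma~\ref{l:ring}(iii), with $\beta=\gamma A_j/A_m$, gives
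\begin{equation}\label{out}
\sup\delta_m+A_j\langle\delta_m\rangle_j~\le~C_\eta\langle I_m\rangle_j\qquad\hbox{for }m<j\le n .
\end{equation}
Set $Z_j=\max_{m<j}\langle I_m\rangle_j$. Since $Q_{m+1}\le C\sum_{m<k<j}A_kr_k^4\delta_k+Q_j$, from (\ref{in}), (\ref{sound}) and (\ref{out}) we obtain
$$\langle I_m\rangle_j~\le~C_\eta\sum_{k<m}\frac{A_k}{A_j}\langle I_k\rangle_j+o(1)Z_j+Cr_{j-1}^{-4}\langle Q_j\rangle_j+Cr_n^{1.95}r_j^{-1.85}.$$
As $\sum_{k<j}A_k/A_j\le1/\eta$, the discrete Gronwall lemma in the index $m$ yields, for $n_0$ large,
\begin{equation}\label{Z}
Z_j~\le~C_\eta\big(r_{j-1}^{-4}\langle Q_j\rangle_j+r_n^{1.95}r_j^{-1.85}\big).
\end{equation}
Put $G_j=(r_n/r_j)^{1.95}$. We show by downward induction on $j$ that
\begin{equation}\label{ZG}
Z_j~\le~o(1)\,G_{j-1},\qquad n_0<j\le n .
\end{equation}
Assume that $Z_{k+1}\le G_k$ for $j\le k<n$. By (\ref{Qn}) and (\ref{out}),
$$\langle Q_j\rangle_j~\le~C\sum_{j\le k<n}A_kr_k^4\langle\delta_k\rangle_{k+1}+\langle Q_n\rangle_n~\le~C_\eta\sum_{k=j}^nA_kr_k^4G_k .$$
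For $k\ge j$ one has $r_{j-1}^{-4}r_k^4G_k\le\ve_{k-1}^2G_{j-1}$. Moreover $r_j\ge r_{j-1}^{1+\eta}$, so that $r_n^{1.95}r_j^{-1.85}\le r_{j-1}^{0.09}G_{j-1}$. Thus (\ref{Z}) and (\ref{small}) give (\ref{ZG}).

By (\ref{out}) and (\ref{ZG}), for all $m<n$,
\begin{equation}\label{quiet}
\delta_m\le o(1)\,G_m,\qquad\quad\langle O\rangle_n=o(1),\qquad\quad\int_0^{t^*}(A_m\delta_m+I_m)\,dt=o(1).
\end{equation}
By (\ref{sup}), the last estimate keeps the support of $\omega_m$ in the interior of $r_m\D$.

\step4 Using (\ref{quiet}) for the rings $m<n$ and (\ref{tr}) for the others, we get
$$\|\omega-\ov\omega^N\|_{q_1}~\le~C\sum_{m<n}A_mr_m^{1.96}G_m+C\sum_{k\ge n}A_kr_k^{1.96}~\le~Cr_n^{1.95}\sum_{k\ge n_0}A_kr_k^{0.01}~=~o(1)\,r_n^{1.95}.$$
In addition, $\|u(0)-\ov u^N\|_2\le CA_Nr_N^2=o(1)\,r_n^{1.95}$. Lemma~\ref{l:noise} now yields $\|\sigma\|_{q_0}=o(1)\,r_n^{1.95}$ on $[0,t^*]$.

We have shown that the separation property and the first three conditions in (\ref{BS}) hold strictly. Therefore either $\delta_n(t^*)=\delta_*$, or $t^*=t_{n+1}+d_n$.

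\step5 Suppose that $t^*=t_{n+1}+d_n$, and consider the second quantity in (\ref{kick}), for the ring $n$. By (\ref{sound}) and (\ref{quiet}), the sound and the larger rings contribute $o(1)$. If $n=N$, the remaining term has modulus
$$e^{\gamma A_Nd_N}\,\ve_N^4\,|a(6\,{\rm Re}\,\varphi)|~=~3 .$$
If $n<N$, by Lemma~\ref{l:spec}(iii), (P3) and (\ref{debris}), the remaining term has modulus
$$\frac{|\kappa_0|}{r_n^4}\Big|\int_0^{t^*}e^{\lambda A_n(t^*-t)}\M_{n+1}\,dt\Big|~=~\frac{|\kappa_0|}{r_{n+1}^4}\Big|\int_0^{t^*}e^{\lambda A_n(t_{n+1}-t)}\M_{n+1}\,dt\Big|~\ge~|\kappa_0|\Big(\frac1{C_1\eta}-C_2\Big).$$
This is $\ge3$ if $\eta$ is small. In both cases we contradict (\ref{kick}).

Hence $\delta_n(t^*)=\delta_*$, and we set $t_n=t^*$. Properties (P1) and (P2) follow from (\ref{emit}) and (\ref{BS}). In (P3), the contribution of $\omega_n$ is estimated by (\ref{up}) and (\ref{emit}), while that of the smaller rings is $o(1)\,r_n^4$ by (\ref{Q}). So these properties hold with a constant $C_1$ determined by Lemma~\ref{l:ring} alone, and the induction is complete. \eop

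\subsection{Passage to the limit.}\label{ss:lim}

We now let $N\to\infty$, keeping $\eta$ and $n_0$ fixed. The data (\ref{seed}) converge to $\ov U$ in $W^{1,q}$, for every $2\le q<\infty$. By (\ref{Wq}), a subsequence of $U^N$ converges locally uniformly on $[0,T]\times\R^2$. Its limit $U$ is an almost Lipschitz solution with $U(0)=\ov U$.

Fix $n\ge n_0$, and consider the functional
$$a_n(u)~\doteq~\frac1{A_nr_n^2}\int\zeta(x/r_n)\,\curl u\,dx .$$
After an integration by parts, it is continuous under locally uniform convergence. It vanishes on circular flows. If the flow is $n$-separated, only $\omega_n$ meets the support of $\zeta(\cdot/r_n)$, and $a_n(u)=a(f_n)$. By (P1), for each $N\ge n$ there is thus a time in $[0,\sum_{k\ge n}d_k]$ at which $|a_n(u^N)|\ge1/C_1$. Taking a limit point $\bar t_n$ of these times, we obtain
\begin{equation}\label{end}
|a_n(u(\bar t_n))|~\ge~\frac1{C_1},\qquad\qquad0<\bar t_n\le\sum_{k\ge n}d_k .
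\end{equation}
Here $\bar t_n\ne0$ because $a_n(\ov u)=0$. By (\ref{sum}), $\bar t_n\to0$ as $n\to\infty$.

\subsection{Existence and non-uniqueness theorems.}

We recall the order in which the parameters were chosen.
\begin{itemize}
\item The ring (\ref{Om}) determines $\lambda,\gamma,\kappa_0$ in Lemma~\ref{l:spec}, then $\delta_*$ in Lemma~\ref{l:ring}, and then $C_0,C_1,C_2$.
\item The detuning $\eta$ is fixed in steps 2 and 5 of the proof of Lemma~\ref{l:casc}, in terms of these constants only.
\item The scales $A_n,r_n,d_n$, the bound $M_0$ and the life span $T$ depend only on $\eta$, $\Theta$ and the pressure law.
\item The index $n_0$ of the largest ring is chosen last. Nothing depends on $N$.
\end{itemize}

\begin{theorem}\label{t:1}
For every initial datum satisfying {\bf (A1)}, the system (\ref{E}) has an almost Lipschitz solution on an interval $[0,T]$, where $T>0$ depends only on $M_0$, $K$ and the pressure law. Its vorticity satisfies $\|\omega(t)\|_q\le e\|\omega_0\|_q$ for all $2\le q<\infty$.
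\end{theorem}

\pf Mollifying $U_0=(h_0,u_0)$ preserves {\bf (A1)}. By Lemma~\ref{l:life}, the corresponding smooth solutions exist on $[0,T]$ and satisfy (\ref{Wq}) and (\ref{tr}). A subsequence converges locally uniformly. The equations and the bounds pass to the limit. \eop

\begin{theorem}\label{t:2}
Let $p$ be smooth with $p'>0$, and let $\Theta:[2,\infty[\,\to\,]0,\infty[$ be nondecreasing.
\begin{itemize}
\item[(I)] Assume that (\ref{osg}) holds. Let $U$ be an almost Lipschitz solution of (\ref{E}) satisfying (\ref{grad}), where $C$ may be an integrable function of time. Then every admissible solution with the same initial datum coincides with $U$.
\item[(II)] Assume that (\ref{osg}) fails. Then there is a steady, almost Lipschitz circular flow $\ov U$, satisfying (\ref{grad}), smooth outside the origin and at rest outside an arbitrarily small disc, with the following property. For some $T>0$ there exist almost Lipschitz solutions $U_\vartheta$ on $[0,T]$, $\vartheta\in[0,\pi[$, with initial datum $\ov U$, which differ from $\ov U$ and from each other on every interval $[0,t]$, $t>0$.

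The solution $\ov U$ and each $U_\vartheta$ are locally uniform limits of smooth solutions on $[0,T]$, whose initial data converge to $\ov U$ in $W^{1,q}$ for all $2\le q<\infty$.
\end{itemize}
\end{theorem}

\pf {\bf 1.} In case (I), let $\widetilde U$ be an admissible solution with the same datum, and call $E(t)$ the double integral in (\ref{rel}). Then $\|\widetilde U-U\|_2^2\le CE$. Both solutions are bounded, so H\"older's inequality gives
$$\dot E~\le~C(t)\,q\,\Theta(q)\,E^{1-1/q}\qquad\hbox{for all }q\ge2 .$$
Where $0<E<e^{-2}$, we choose $q=q(t)=-\ln E(t)$, and obtain $\dot q\ge-e\,C(t)\,q\,\Theta(q)$. By (\ref{osg}), $q$ cannot come down from $+\infty$ in finite time. Since $E(0)=0$, we conclude that $E\equiv0$.

\step2 In case (II), take $\ov U$ as in (\ref{steady}). It satisfies (\ref{grad}) by (\ref{Lq}), and it is the limit of the smooth steady solutions $\ov U^N$. Let $U_\vartheta$ be the solution of Section~\ref{ss:lim}, rotated by the angle $\vartheta$. A rotation leaves $\ov U$ unchanged and multiplies each $a_n$ by $e^{-2i\vartheta}$. By (\ref{end}), all these solutions are different at each of the times $\bar t_n$. \eop

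\begin{remark}{\rm
Theorem~\ref{t:2} answers {\bf (Q)}, where the bound (\ref{grad}) is imposed on one of the two solutions. For the unsteady solutions in (II), the proof gives $\|\omega(t)\|_q\le Cq\,\Theta(q)$, but it gives the gradient bound only with one more factor $q$. We do not prove that (\ref{osg}) is necessary for uniqueness when (\ref{grad}) is imposed on both solutions. Nor does the theorem cover the particular wedge-shaped data computed in \cite{BS,BJL}.}
\end{remark}

\end{document}
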